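\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The Segr\'e--Silberberg effect]{The Segr\'e--Silberberg effect for a rigid ball\\ carried by a Poiseuille flow in an unbounded pipe}
\author{Claude}
\date{Autonomous unpublished manuscript}

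\begin{abstract}
A neutrally buoyant ball carried by a laminar pipe flow is observed to leave both the axis and the wall, and to settle at an intermediate radius. We prove this for the full three-dimensional evolution problem coupling the Navier--Stokes equations with Newton's laws, when the radius of the ball and the Reynolds number are below two independent thresholds. The motion along the axis is unstable. Weak solutions that start near the laminar state, off the axis and not too close to the wall, are global and converge to a steady motion inside a fixed annulus. The proof rests on a Lyapunov functional built from the lift force. This functional exists up to the energy stability threshold of the Poiseuille flow, and in that whole range we justify the migration law of the formal asymptotic theories. The sign of the lift is determined without numerical computation.
\end{abstract}
\maketitle
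\tableofcontents

\section{Introduction}
\subsection{Context}
Segr\'e and Silberberg \cite{SS} pumped a dilute suspension of neutrally buoyant spheres through a circular pipe and found that the spheres gather at about $0.6$ pipe radii from the axis. This effect is now the basis of inertial particle sorting. It is nonlinear in an essential way, since the reversibility of the Stokes equations forbids any lateral drift of a sphere \cite{Bre}. It is also very weak. For a ball of relative radius $\e$ at Reynolds number $\lambda$, the lateral force is of order $\lambda^2\e^4$, and its sign results from a competition between the wall and the curvature of the velocity profile.

Bonheure, Hillairet, Patriarca and Sperone \cite{BHPS} put this effect forward as a motivation for studying the long-time behavior of a solid in a Poiseuille flow, and they record the full nonlinear problem as open. They treat an ellipse in a plane channel, attached to springs that bring it back to the centerline. Here we consider the situation of the experiment: a free ball in a three-dimensional pipe, whose final position is selected by the fluid alone.

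\subsection{Model}
We write $x=(x_\perp,x_3)\in\R^2\times\R$ and set
\[
\Pi\doteq\{|x_\perp|<1\},\qquad U(x)\doteq(1-|x_\perp|^2)e_3 .
\]
The units are chosen so that the radius of the pipe and the density and viscosity of the fluid equal $1$. The Poiseuille flow is $\lambda U$, where $\lambda$ is the Reynolds number. The solid is the homogeneous ball $B_X=B(X,\e)$ of density $1$. Its center is $X=(b,z)\in\R^2\times\R$ and its angular velocity is $\omega$. With $Du=\frac12(\nabla u+\nabla u^\top)$, $\mathbb T=2Du-p\mathbb I$ and $n$ the normal pointing out of the ball, the system is
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla u=\dv\mathbb T,\qquad \dv u=0\qquad\text{in }\Pi\setminus\overline{B_{X(t)}},\\
&u=0\ \text{ on }\partial\Pi,\qquad u-\lambda U\to0\ \text{ as }|x_3|\to\infty,\\
&u=\dot X+\omega\times(x-X)\ \text{ on }\partial B_{X(t)},\\
&\tfrac{4\pi}3\e^3\ddot X=\int_{\partial B_X}\mathbb Tn,\qquad
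\tfrac{8\pi}{15}\e^5\dot\omega=\int_{\partial B_X}(x-X)\times\mathbb Tn ,
\end{aligned}\right.
\end{equation}
with initial data $X_0=(b_0,z_0)$ and $u_0$. We always extend $u$ to the ball by the rigid velocity. A \emph{steady motion} is a solution with $\dot X=ce_3$ constant, $u(t,x)=u_0(x-cte_3)$ and $u_0-\lambda U\in H^1(\Pi)$.

The energy stability threshold $\lambda_E$ is the largest number such that
\begin{equation}\label{lamE}
\lambda_E\Big|\int_\Pi(w\cdot\nabla U)\cdot w\Big|\le\int_\Pi|\nabla w|^2
\end{equation}
for all solenoidal $w\in H^1_0(\Pi)$. The Poincar\'e inequality gives $\lambda_E>5$. The numerical value, which we do not use, is about $81.5$ \cite{JC}.

\subsection{Previous related references}
The accepted explanation of the effect comes from formal expansions. Cox and Brenner \cite{CB} expressed the migration velocity at small Reynolds number through the Green function of the duct. It was evaluated for a plane channel in \cite{HL,VC}, near a single wall by Cox and Hsu \cite{CH}, and for the pipe by Ishii and Hasimoto \cite{IH}. Finite Reynolds numbers are treated by matched asymptotics in \cite{SH} for the channel and in \cite{MMG} for the pipe; see also \cite{HLR}. These works replace the evolution problem by a quasi-steady one, do not estimate the remainders, and find the equilibria numerically. Direct simulations support their predictions \cite{Yang}.

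On the mathematical side, the closest work we know of is that of Galdi and Heuveline \cite{GH}. They study steady motions of a disk in a plane Poiseuille flow, and reduce the search for equilibrium heights to a scalar equation whose coefficients are computed numerically. For a body subject to restoring forces, uniqueness of the symmetric equilibrium is proved in \cite{BGG} and convergence to it in \cite{BHPS}. We are not aware of an earlier proof that \eqref{sys} has an off-axis steady motion, or that a free particle migrates to one.

\subsection{Main contributions}
Suppose that an external lateral force holds the ball at the cross-sectional position $b$, leaving it free to rotate and to move along the pipe. Proposition~\ref{prop:held} gives a corresponding steady flow $u_X$, with $\|u_X-\lambda U\|_{H^1}\le C\lambda\e^{3/2}$. The lateral force $L(b)$ that this flow exerts on the ball is the \emph{lift}. Weak solutions and compatible data are defined in Section~\ref{sec:weak}. Our main result is the following.

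\begin{theorem}\label{th:main}
There are absolute constants $\lambda_0>0$ and $0<r_-<r_+<1$ with the following property. For every $0<\eta<(1-r_+)/2$ there exist $\e_0,\delta>0$ such that, if $0<\lambda\le\lambda_0$ and $0<\e\le\e_0$, then:
\begin{itemize}
\item[(i)] The steady motions with $|b|\le1-\eta$ are exactly the flows $u_X$ with $|b|\in\{0,r_1,\dots,r_N\}$, for some $1\le N<\infty$ and some radii $r_j\in(r_-,r_+)$.
\item[(ii)] For all compatible data such that
\begin{equation}\label{data}
0<|b_0|\le1-2\eta,\qquad\|u_0-u_{X_0}\|_{L^2(\Pi)}\le\delta|b_0|\sqrt\e,
\end{equation}
there is a global weak solution. Every global weak solution with these data satisfies
\begin{equation}\label{conv}
\lim_{t\to\infty}b(t)=b_\infty,\qquad\lim_{t\to\infty}\|u(t)-u_{(b_\infty,z(t))}\|_{L^2(\Pi)}=0,
\end{equation}
with $|b_\infty|\in\{r_1,\dots,r_N\}$. In particular, the motion along the axis is unstable.
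\item[(iii)] At least one circle $|b|=r_j$ is asymptotically stable: if $\big||b|-r_j\big|+\|u-u_X\|_{L^2}$ is initially small, then it remains small and tends to zero.
\end{itemize}
\end{theorem}

No relation between $\lambda$ and $\e$ is required. Inserting the ball in the Poiseuille flow with a velocity of order one perturbs the flow by $O(\e^{3/2})$ in $L^2$. Hence, for small $\e$, condition \eqref{data} covers such an insertion at any fixed point off the axis. Since $u$ is rigid on the ball, \eqref{conv} implies that $\dot X$ and $\omega$ converge as well.

Most of the analysis holds for all $\lambda<\lambda_E$. In \eqref{deff} we define an odd function $f_\lambda\in C^1(-1,1)$ through linear problems posed in the pipe without the ball. It is the migration velocity of the formal theories.

\begin{theorem}\label{th:second}
Let $0<\lambda<\lambda_E$.
\begin{itemize}
\item[(i)] Given $\eta\in(0,1)$, if $\e$ is small enough then every global weak solution with $|b|\le1-\eta$, whatever its energy, converges to a steady motion in the sense of \eqref{conv}.
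\item[(ii)] Fix $|b_0|<1$ and let $\e\to0$, with compatible data such that $\|u_0-\lambda U\|_{L^2}=o(\sqrt\e)$. Then global weak solutions exist for small $\e$. For any choice of them, $b(\tau/(\lambda^2\e^3))$ converges, locally uniformly in $\tau\ge0$, to the solution of
\[
\frac{d\bar b}{d\tau}=f_\lambda(|\bar b|)\frac{\bar b}{|\bar b|},\qquad\bar b(0)=b_0 .
\]
\end{itemize}
\end{theorem}

The direction of migration is given by the next statement.

\begin{theorem}\label{th:sign}
We have $f_0'(0)\ge\frac{25}{576}$. Moreover $f_\lambda(r)\to-\frac{55}{144}$ as $r\to1$, locally uniformly in $\lambda\in[0,\lambda_E)$.
\end{theorem}

The shear rate of $U$ at the wall is $2$, so the second constant agrees with the coefficient $55/576$ found by Cox and Hsu \cite{CH} for a unit shear in a half-space.

The proofs have three ingredients. First, the lift is radial, so $L=-\nabla\Phi$ for a potential $\Phi$. We show that $\frac12\|u-u_X\|_{L^2}^2+\Phi(b)$ is a Lyapunov functional for \eqref{sys}, with no error term, although the system is driven. The comparison of a weak solution with a steady flow carried into the moving geometry is inspired by \cite{BHPS}. We use the whole family $u_X$, which is the one computed in the constrained simulations of \cite{Yang}. Convergence then follows from a perturbed energy and the \L ojasiewicz inequality, as in the work of Haraux and Jendoubi \cite{HJ}.

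Second, we compute the lift as $\e\to0$, starting from the reciprocal identity of \cite{CB,HL}. The lift vanishes on the axis, so the asymptotics must hold in $C^1$. We obtain this by interpolating between a real estimate with a rate and a crude bound for complex positions of the ball. Third, we reduce $f_0'(0)$ to one integral of a closed expression in Bessel functions, and bound it from below by means of a Riccati equation.

We do not prove that $N=1$, we do not compute the radii $r_j$, and we do not treat balls starting within a distance $O(\e)$ of the wall. The constant $\lambda_0$ is not explicit. It can be any number below $\lambda_E$ such that $f'_\lambda(0)>0$ on $[0,\lambda_0]$.

\subsection{Organization of the paper and notations}
Sections~\ref{sec:weak} and~\ref{sec:cauchy} define and construct weak solutions. Sections~\ref{sec:lift1} and~\ref{sec:lift2} analyze the lift. Theorems~\ref{th:main} and~\ref{th:second} are proved in Section~\ref{sec:conv}. Theorem~\ref{th:sign} is proved in Appendices~\ref{app:wall} and~\ref{app:axis}, where some letters are reused with a local meaning.

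We fix $0<\Lambda<\lambda_E$ and $\eta\in(0,1)$, and assume $|\lambda|\le\Lambda$. The radius $\e<\eta/8$ is taken small in terms of $\Lambda$ and $\eta$. Unless stated otherwise, constants depend only on $\Lambda$ and $\eta$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\Pi)$, $\|\cdot\|_p$ for the $L^p$ norm, and $\av\varphi$ for the mean of $\varphi$ over $B_X$. We set $\tilde x=x-X$ and $\rho=|\tilde x|$. We use the Bogovskii operator and the local regularity and exterior expansions of Stokes flows \cite[Chapters III--V]{Galdi}, as well as the classical Stokes flows around a sphere \cite{KK}.

\section{Weak formulation of the coupled problem}\label{sec:weak}
\subsection{Removing the Poiseuille flow}
Let $V$ be the space of solenoidal fields in $H^1_0(\Pi)$, with norm $\|\nabla\varphi\|$, and
\[
V_X\doteq\{\varphi\in V: D\varphi=0\text{ in }B_X\},\qquad V_X^0\doteq\{\varphi\in V_X:\av\varphi_\perp=0\}.
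\]
The Sobolev inequality gives
\begin{equation}\label{mean}
|\av\varphi|\le C\e^{-1/2}\|\nabla\varphi\|\qquad\forall\varphi\in V.
\end{equation}
By scaling from the unit ball, every solenoidal $\psi\in H^1(B_X)$ has a solenoidal extension $\tilde\psi$, supported in $B(X,2\e)$, with
\begin{equation}\label{ext}
\|\nabla\tilde\psi\|\le C\big(\|\nabla\psi\|_{L^2(B_X)}+\e^{1/2}|\av\psi|\big).
\end{equation}
Subtracting the extension of $\psi-\av\psi$ or of $\psi$, we find for $\psi\in V$
\begin{equation}\label{dist}
\operatorname{dist}(\psi,V_X)\le C\|\nabla\psi\|_{L^2(B_X)},\qquad
\operatorname{dist}(\psi,V^0_X)\le C\big(\|\nabla\psi\|_{L^2(B_X)}+\e^{1/2}|\av\psi|\big).
\end{equation}

Write $u=\lambda U+v$ and set
\[
\cA(v;\varphi)\doteq(\nabla v,\nabla\varphi)+\big((\lambda U+v)\cdot\nabla v+\lambda v\cdot\nabla U,\varphi\big).
\]
Multiply \eqref{sys} by a field $\varphi(t)\in V_{X(t)}$. Since the two densities are equal and $\Delta U$ is a gradient, we get
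\begin{equation}\label{weak}
\frac d{dt}(v,\varphi)=(v,\partial_t\varphi)-\cA(v;\varphi).
\end{equation}
The field $v$ is not rigid on the ball, so it cannot serve as a multiplier. We call \emph{lifting} a map $X\mapsto s_X$, continuous into $V$ and $C^1$ into $L^2$, such that $D(\lambda U+s_X)=0$ in $B_X$. One example is $\lambda\ell_X$, where
\[
\ell_X\doteq\operatorname{curl}\Big[\chi_0(\rho/\e)\big(\tfrac23b\cdot\tilde x_\perp+\tfrac14|\tilde x_\perp|^2\big)\,e_3\times\tilde x\Big]
\]
and $\chi_0\in C_c^\infty([0,2))$ equals $1$ on $[0,1]$. Indeed $U+\ell_X=U(X)$ in $B_X$. Note that $\|\nabla\ell_X\|\le C\e^{3/2}$ and $\av{\ell_X}=O(\e^2)e_3$.

\subsection{Definition of weak solutions}
The data are \emph{compatible} if $u_0-\lambda(U+\ell_{X_0})$ belongs to the closure of $V_{X_0}$ in $L^2$.

\begin{definition}\label{def:weak}
A weak solution on $[0,T)$ is a pair $(X,u=\lambda U+v)$ attaining the initial data and such that, locally in $[0,T)$:
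\begin{itemize}
\item[(i)] $X$ is Lipschitz, $|b|<1-2\e$, $v\in C_w(L^2)\cap L^2(V)$, $Du=0$ in $B_X$, and $\dot X=\av u$;
\item[(ii)] \eqref{weak} holds for all $\varphi\in L^\infty(V)\cap W^{1,\infty}(L^2)$ with $\varphi(t)\in V_{X(t)}$;
\item[(iii)] there is a bounded measurable $m(t)\ge0$ with $m(0)=0$ such that, for $s_X=\lambda\ell_X$, $w=v-s_X$ and all $t_1\le t_2$,
\begin{equation}\label{energy}
\Big[\tfrac12\|w\|^2+m\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\Big(\cA(v;w)+(\dot X\cdot\partial_Xs_X,w)+\big(1-\tfrac\lambda{\lambda_E}\big)m\Big)dt\le0 .
\end{equation}
\end{itemize}
\end{definition}

The term $\cA(v;w)$ is integrable because $(u\cdot\nabla w,w)=0$. The function $m$ records the energy that approximate solutions might lose at infinity. Solutions satisfying the usual strong energy inequality correspond to $m=0$ almost everywhere, so our theorems apply to them too.

\begin{lemma}\label{lem:lift}
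Inequality \eqref{energy} holds, with the same $m$, for every lifting defined along the trajectory.
\end{lemma}
\begin{proof}
Let $s,\tilde s$ be two liftings evaluated at $X(t)$, and let $w=v-s$, $\tilde w=v-\tilde s$. Then $\frac12\|\tilde w\|^2-\frac12\|w\|^2=(v,s-\tilde s)+\frac12\|\tilde s\|^2-\frac12\|s\|^2$. By \eqref{weak} with $\varphi=s-\tilde s$, the derivative of this quantity is $\cA(v;w)-\cA(v;\tilde w)+(\partial_ts,w)-(\partial_t\tilde s,\tilde w)$. We add this identity to \eqref{energy}.
\end{proof}

\section{Existence of weak solutions}\label{sec:cauchy}
We first fix the geometry by a change of variables. Take a smooth function $\theta$, equal to $1$ on $[0,\eta/4]$ and to $0$ near $[1,\infty)$, with $|\theta'|\le(1-\eta/2)^{-1}$. For $|b|\le1-\eta$, the map
\[
\Psi_X(x)\doteq x+\theta(|x_\perp|)\,b+ze_3
\]
is a diffeomorphism of $\Pi$ with Jacobian bounded below. On $B(0,2\e)$ it is the translation by $X$. The Piola transform
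\[
T_X\varphi\doteq\big((\nabla\Psi_X)\varphi/\det\nabla\Psi_X\big)\circ\Psi_X^{-1}
\]
is an isomorphism of $L^2$ and of $V$. It maps $V_0$ onto $V_X$ and $V_0^0$ onto $V^0_X$. For $\varphi\in V$, the map $X\mapsto T_X\varphi$ is continuous into $V$ and $C^1$ into $L^2$, with $\|\partial_XT_X\varphi\|\le C\|\nabla\varphi\|$. The same holds for $T_X^{-1}$.

\begin{theorem}\label{th:exist}
Let $0<\lambda\le\Lambda$. For compatible data with $|b_0|<1-\eta$, there is a weak solution on some interval $[0,T)$ such that either $T=\infty$ or $|b(t)|\to1-\eta$ as $t\to T$.
\end{theorem}
\begin{proof}
In this proof the constants may depend on $\e$. Let $(\psi_j)$ be a basis of $V_0$. We look for $v_n=\lambda\ell_{X_n}+w_n$, with $w_n=\sum_{j\le n}a_j(t)T_{X_n}\psi_j$, such that
\[
\dot X_n=\lambda U(X_n)+\av{w_n},\qquad(\partial_tv_n,T_{X_n}\psi_j)+\cA(v_n;T_{X_n}\psi_j)=0\quad(j\le n).
\]
We take $X_n(0)=X_0$ and $w_n(0)\to u_0-\lambda(U+\ell_{X_0})$ in $L^2$. This is a smooth system of ordinary differential equations, and it satisfies \eqref{energy} with $m=0$ and with equality. The integrand is
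\[
q(w_n)\doteq\|\nabla w_n\|^2+\lambda(w_n\cdot\nabla U,w_n)\ge(1-\lambda/\lambda_E)\|\nabla w_n\|^2
\]
plus terms containing the smooth, compactly supported factor $\ell_{X_n}$. These terms are bounded by $C(1+\|w_n\|^2)$ and are continuous for the topology of $L^2_{loc}$. Hence the solution exists up to the first time $T_n\le\infty$ at which $|b_n|=1-\eta$. On bounded time intervals, $w_n$ is bounded in $L^\infty(L^2)\cap L^2(V)$ and $X_n$ is uniformly Lipschitz. Along a subsequence, $T_n\to T>0$ and $X_n\to X$ locally uniformly. The stated alternative follows.

The forms $\cA(v_n;\cdot)$ are bounded in $L^{4/3}(V')$, so the functions $(w_n,T_{X_n}\psi_j)$ are equicontinuous for each $j$. After a further extraction, $w_n(t)\rightharpoonup w(t)$ in $L^2$ for every $t$, and $w\in C_w(L^2)$. Consequently $\dot X_n\to\dot X$ pointwise and, by the bound in $L^2(V)$, $w_n\to w$ in $L^2(L^2_{loc})$. We obtain \eqref{weak} for $\varphi=T_X\psi_j$. For a general $\varphi$, we approximate $T_X^{-1}\varphi$ in $L^4(V_0)\cap H^1(L^2)$ by finite sums $\sum c_j(t)\psi_j$.

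By Helly's theorem we may assume that $\|w_n(t)\|$ converges for every $t$. Set $m(t)=\lim\frac12\|w_n(t)-w(t)\|^2$, so that $\frac12\|w_n\|^2\to\frac12\|w\|^2+m$. Weak convergence and the Poincar\'e inequality give
\[
\liminf\int_{t_1}^{t_2} q(w_n)=\int_{t_1}^{t_2} q(w)+\liminf\int_{t_1}^{t_2} q(w_n-w)\ge\int_{t_1}^{t_2}\big(q(w)+(1-\lambda/\lambda_E)m\big).
\]
This proves \eqref{energy}.
\end{proof}

\section{Lift estimate -- Preliminary results}\label{sec:lift1}
\subsection{The ball held at a given lateral position}
We look for $v\in\lambda\ell_X+V_X^0$ and $L\in\R^2\times\{0\}$ such that
\begin{equation}\label{held}
\cA(v;\varphi)-c(\partial_3v,\varphi)=-L\cdot\av\varphi\quad\forall\varphi\in V_X,\qquad\text{where } ce_3\doteq\av{\lambda U+v}.
\end{equation}
Steady motions are the solutions with $L=0$. We introduce the bilinear forms
\[
\n(\psi,\varphi)\doteq\big((U-U(X))\cdot\nabla\psi+\psi\cdot\nabla U,\varphi\big),\qquad
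a_\lambda(\psi,\varphi)\doteq(\nabla\psi,\nabla\varphi)+\lambda\n(\psi,\varphi).
\]
The transport part of $\n$ is antisymmetric, so $a_\lambda$ is coercive on $V$ by \eqref{lamE}. With $\zeta=v-\lambda\ell_X$, equation \eqref{held} becomes
\begin{equation}\label{held2}
a_\lambda(v,\varphi)+\mathcal Q(\varphi)=-L\cdot\av\varphi,\qquad\mathcal Q(\varphi)\doteq\big((v-\av\zeta)\cdot\nabla v,\varphi\big).
\end{equation}
Let $\rho_1=\min(\rho,1)$. The Poincar\'e and Hardy inequalities give, with absolute constants,
\begin{equation}\label{nbound}
\begin{aligned}
|\n(\psi,\varphi)|&\le C\|\nabla\psi\|\,\|\varphi\|&&\text{if }\psi\in V,\\
|\n(\psi,\varphi)|&\le C\big\|\rho_1|\psi|+\rho_1^2|\nabla\psi|\big\|\,\|\nabla\varphi\|&&\text{if }\varphi\in V.
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:held}
For $|b|\le1-\eta$, problem \eqref{held} has exactly one solution $(v_X,L(b))$ with $\|\nabla v_X\|\le\e$. Furthermore:
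\begin{itemize}
\item[(i)] $X\mapsto v_X$ is a lifting, and $\|\nabla v_X\|+\|\partial_Xv_X\|\le C|\lambda|\e^{3/2}$;
\item[(ii)] $L(b)=L_1(|b|)\,b/|b|$, where $L_1(r)$ is odd in $r$, even in $\lambda$, and zero for $\lambda=0$;
\item[(iii)] as a function of $(r,\lambda)$, $L_1$ extends holomorphically to a complex neighborhood of $[-1+\eta,1-\eta]\times[-\Lambda,\Lambda]$ that is independent of $\e$, and $|L_1|\le C\e^2$ there.
\end{itemize}
\end{proposition}
\begin{proof}
We restrict \eqref{held2} to $\varphi\in V_X^0$ and pull it back by $T_X$. This gives an equation for $T_X^{-1}\zeta$ in the fixed space $V^0_0$. Its coefficients are independent of $z$ and are polynomials in $\lambda$, $b$ and $1/\det\nabla\Psi_X$. The field $T_X^{-1}\ell_X$ is affine in $b$. The linear part has a uniformly bounded inverse for real parameters. By a Neumann series, this remains true in a complex neighborhood independent of $\e$.

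The quadratic part has norm $O(\e^{-1/2})$ by \eqref{mean}, and the source is $O(|\lambda|\e^{3/2})$. The fixed point map is therefore a contraction on the ball of radius $C\e$. Its fixed point is $O(|\lambda|\e^{3/2})$, and it is holomorphic in $(b,\lambda)$ as a uniform limit of Picard iterates. Cauchy's estimates and the properties of $T_X$ give (i).

The left-hand side of \eqref{held2} now vanishes on $V_X^0$, which defines $L$. Testing with the extensions \eqref{ext} of the constant fields $e_1,e_2$ gives (iii). The problem is invariant under rotations about the axis and reflections in planes containing it, while $\tilde x_3\mapsto-\tilde x_3$ changes $\lambda$ into $-\lambda$. Assertion (ii) thus follows from uniqueness.
\end{proof}

We set $u_X\doteq\lambda U+v_X$ and define the \emph{lift potential}
\[
\Phi(b)=\Phi(|b|)\doteq-\int_0^{|b|}L_1(r)\,dr,\qquad\text{so that }L=-\nabla\Phi.
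\]
For $j=1,2$, let $W^j\in V_X$ be the Stokes flow produced by a unit force $e_j$ acting on the ball:
\begin{equation}\label{defW}
(\nabla W^j,\nabla\varphi)=\av\varphi_j\quad\forall\varphi\in V_X,\qquad M_{ij}\doteq(\nabla W^i,\nabla W^j)=\av{W^j}_i .
\end{equation}
By \eqref{mean} and \eqref{ext}, the eigenvalues of the mobility matrix $M$ lie between $C^{-1}\e^{-1}$ and $C\e^{-1}$. By symmetry, $M$ is diagonal when $b=re_1$. As in the proof above, $T_X^{-1}W^j$ is holomorphic in $b$ and is $O(\e^{-1/2})$ in $V$. In particular $\|\partial_XW^j\|\le C\e^{-1/2}$. The normalized migration velocity is
\begin{equation}\label{defF}
F_\e(r,\lambda)\doteq\frac{M_{11}(re_1)L_1(r)}{\lambda^2\e^3}.
\end{equation}
By Proposition~\ref{prop:held} and the maximum principle in $\lambda$, it is holomorphic and $O(\e^{-2})$ in a fixed complex neighborhood. Hence, for real $(r,\lambda)$,
\begin{equation}\label{crude}
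|\partial_r^jF_\e|\le C_j\e^{-2}\qquad\forall j\ge0.
\end{equation}

\subsection{Stokes flows around a small ball}\label{sec:stokes}
Let $X=re_1$, $E=DU(X)$ and $W=W^1$. Let $S_\e\in V$ be orthogonal to $V_X$ and such that $D(U+\e^3S_\e)=0$ in $B_X$. Thus $\e^3S_\e$ is the Stokes disturbance created by a free ball. The reflection $x_3\mapsto-x_3$ shows that
\begin{equation}\label{nolift}
\av{S_\e}_\perp=0 .
\end{equation}
The point analogues of $W$ and $S_\e$ are the solenoidal fields $G$ and $S$ that vanish on $\partial\Pi$ and solve
\[
-\Delta G+\nabla p_G=e_1\delta_X,\qquad-\Delta S+\nabla p_S=\tfrac{20\pi}3\dv(E\delta_X).
\]
In the whole space these fields are
\[
G^\infty=\frac1{8\pi}\Big(\frac{e_1}\rho+\frac{\tilde x_1\tilde x}{\rho^3}\Big),\qquad
S^\infty=-\frac52\,\frac{(\tilde x\cdot E\tilde x)\,\tilde x}{\rho^5}.
\]
The whole-space version of $W$ is $W^\infty=(1+\frac{\e^2}6\Delta)G^\infty$, extended by $e_1/(6\pi\e)$ in $B_X$. That of $S_\e$ is $S_\e^\infty=S_\e^1+S_\e^2$, where
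\[
S^1_\e=\big(1+\tfrac{\e^2}{10}\Delta\big)S^\infty\ \text{ outside }B_X,\qquad S^1_\e=-\e^{-3}E\tilde x\ \text{ in }B_X,\qquad S^2_\e=\e^{-1}Z_0(\tilde x/\e).
\]
Here $Z_0$ is the disturbance created by a free unit ball in the flow $-|x_\perp|^2e_3$. It carries no force, so $|Z_0|+(1+|x|)|\nabla Z_0|\le C(1+|x|)^{-2}$. Note that $G^\infty,W^\infty$ are even in $\tilde x$, whereas $S^\infty,S^1_\e$ are odd.

To pass to the pipe, take a radial $\chi\in C_c^\infty(B(X,\eta/2))$ equal to $1$ near $\{\rho\le\eta/4\}$. Let $\mathcal B$ be the Bogovskii operator of the shell $\{\eta/4<\rho<\eta/2\}$. For any of the whole-space fields $Z$ above, with pressure $p_Z$, set
\[
\mathcal CZ\doteq\chi Z-\mathcal B(Z\cdot\nabla\chi),\qquad h_Z\doteq-\Delta\mathcal CZ+\nabla(\chi p_Z)\ \text{ in the shell},
\]
and $h_Z=0$ elsewhere. For $Z\in\{G,S,W,S_\e\}$ we then have
\begin{equation}\label{split}
Z=Z^s+Z^r,\qquad Z^s=\mathcal CZ^\infty,\qquad(\nabla Z^r,\nabla\varphi)=-(h_{Z^\infty},\varphi).
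\end{equation}
The last problem is posed in $V$ for $G$ and $S$, and we take this as their definition. It is posed in $V_X$ for $W$ and $S_\e$. The same splitting for $W^2$ shows that $\|W^j\|\le C$ for $j=1,2$.

\begin{lemma}\label{lem:stokes}
We have
\begin{gather}
|S^s_\e-S^s|+\rho|\nabla(S^s_\e-S^s)|+\rho^{-1}|W^s-G^s|\le C\rho^{-2}\min(1,\e/\rho),\label{sing}\\
\|\nabla(S_\e^r-S^r)\|+\|\nabla(W^r-G^r)\|\le C\e.\label{reg}
\end{gather}
\end{lemma}
\begin{proof}
The explicit formulas give \eqref{sing}. They also show that $h_{S_\e^\infty}-h_{S^\infty}$ and $h_{W^\infty}-h_{G^\infty}$ are $O(\e)$. Up to $O(\e)$, the fields $S_\e^r,W^r$ are therefore the orthogonal projections of $S^r,G^r$ on $V_X$. Since $S^r,G^r$ solve the homogeneous Stokes system in $\{\rho<\eta/4\}$, their gradients are bounded on $B_X$. By \eqref{dist}, their distance to $V_X$ is $O(\e^{3/2})$.
\end{proof}

\section{Lift estimate -- Identifying the migration velocity}\label{sec:lift2}
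By \eqref{nbound}, the form $\n(S,\cdot)$ is bounded on $V$. Let $Y\in V$ solve
\begin{equation}\label{defY}
a_\lambda(Y,\varphi)=-\n(S,\varphi)\qquad\forall\varphi\in V,
\end{equation}
and define, for $X=re_1$,
\begin{equation}\label{deff}
f_\lambda(r)\doteq-\n(S,G)-\lambda\,\n(Y,G).
\end{equation}
Near $X$, the integrand of $\n(S,G)$ is an odd function, homogeneous of degree $-3$, plus an integrable one. The integral is understood as a principal value.

\begin{proposition}\label{prop:asym}
The function $f_\lambda$ is odd and of class $C^1$, and $f_\lambda'(r)$ is continuous in $(r,\lambda)$. Moreover,
\[
\|F_\e(\cdot,\lambda)-f_\lambda\|_{C^1([-1+\eta,1-\eta])}\le C\e^{1/8}.
\]
\end{proposition}
\begin{proof}
We first prove that $|F_\e-f_\lambda|\le C\e^{1/4}$. By continuity we may assume $\lambda\ne0$.

\emph{Step 1: the linear terms.} Lemma~\ref{lem:stokes} and \eqref{nbound} give
\begin{equation}\label{lin1}
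\|W-G\|\le C\e^{1/2},\qquad|\n(S_\e-S,\varphi)|\le C\e^{1/2}\|\nabla\varphi\|\quad\forall\varphi\in V.
\end{equation}
We claim that
\begin{equation}\label{lin2}
\n(S_\e,W)=\n(S,G)+O(\e^{1/2}).
\end{equation}
Write $\n(S_\e,W)=\n(S_\e,W^r)+\n(S^r_\e,W^s)+\n(S_\e^s,W^s)$, and split $\n(S,G)$ likewise. The first two terms differ from their counterparts by $O(\e^{1/2})$, thanks to \eqref{nbound}, \eqref{reg} and \eqref{lin1}. In the third, the shell contributes a difference $O(\e)$. In $\{\rho<\eta/4\}$ we write
\[
U-U(X)=-2r\tilde x_1e_3-|\tilde x_\perp|^2e_3 .
\]
By \eqref{sing}, the quadratic part contributes a difference bounded by $C\int\rho^{-2}\min(1,\e/\rho)=O(\e|\log\e|)$. For the linear part, the integrands formed from $(S^1_\e,W^\infty)$ and from $(S^\infty,G^\infty)$ are odd, so they contribute nothing. The field $S_\e^2$ contributes at most $C\e\int(\rho+\e)^{-3}=O(\e|\log\e|)$. This proves \eqref{lin2}.

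\emph{Step 2: the quadratic term.} Write
\[
v=v_X=\lambda\e^3S_\e+\lambda^2\e^3Y_\e .
\]
Then $Y_\e\in V_X^0$ by \eqref{nolift}, and \eqref{held2} gives
\begin{equation}\label{Yeps}
a_\lambda(Y_\e,\varphi)=-\n(S_\e,\varphi)-\lambda^{-2}\e^{-3}\mathcal Q(\varphi)\qquad\forall\varphi\in V_X^0 .
\end{equation}
By \eqref{mean} and Proposition~\ref{prop:held}, $|\mathcal Q(\varphi)|\le C\lambda^2\e^{5/2}\|\nabla\varphi\|$. Hence $\|\nabla Y_\e\|\le C\e^{-1/2}$. Setting $v^1=\lambda\e^3\mathcal CS_\e^1$, we deduce
\[
\|\nabla(v-v^1)\|\le C|\lambda|\e^{5/2}.
\]
Since $\av{v^1}=0$ and $\|v^1\|_3\le C|\lambda|\e^2$, it follows that $\|v\|_3+|\av\zeta|\le C|\lambda|\e^2$. The bound on $\mathcal Q$ improves to
\begin{equation}\label{Q1}
|\mathcal Q(\varphi)|\le\big(\|v\|_3\|\varphi\|_6+|\av\zeta|\,\|\varphi\|\big)\|\nabla v\|\le C\lambda^2\e^{7/2}\|\nabla\varphi\|\qquad\forall\varphi\in V.
\end{equation}
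This applies to $W^r$. In $\mathcal Q(W^s)$, the term containing $\av\zeta$ is also $O(\lambda^2\e^{7/2})$. Furthermore,
\[
\|v\cdot\nabla v-v^1\cdot\nabla v^1\|_{3/2}\le C\lambda^2\e^4,\qquad\|W^s\|_3\le C|\log\e|^{1/3}.
\]
Finally, $(v^1\cdot\nabla v^1)\cdot W^s$ is odd in $\{\rho<\eta/4\}$ and is $O(\lambda^2\e^6)$ in the shell. Altogether,
\begin{equation}\label{Q2}
|\mathcal Q(W)|\le C\lambda^2\e^{7/2}.
\end{equation}

\emph{Step 3: convergence of $Y_\e$.} By \eqref{defY}, \eqref{lin1}, \eqref{Yeps} and \eqref{Q1}, we have $|a_\lambda(Y_\e-Y,\varphi)|\le C\e^{1/2}\|\nabla\varphi\|$ on $V_X^0$. Take for $\varphi$ the difference between $Y_\e$ and the projection of $Y$ on $V^0_X$. Coercivity gives
\[
\|\nabla(Y_\e-Y)\|\le C\big(\e^{1/2}+\operatorname{dist}(Y,V_X^0)\big).
\]
The field $Y$ solves a Stokes system whose force is bounded in $L^{4/3}_{loc}$. Near $X$ it is thus bounded in $W^{2,4/3}\subset W^{1,12/5}\subset L^{12}$. By \eqref{dist} and H\"older's inequality, $\|\nabla(Y_\e-Y)\|\le C\e^{1/4}$.

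\emph{Step 4: the reciprocal identity.} We take $\varphi=W$ in \eqref{held2}. Since $(\nabla S_\e,\nabla W)=0$ and $(\nabla Y_\e,\nabla W)=\av{Y_\e}_1=0$, we obtain
\[
F_\e=-\n(S_\e,W)-\lambda\n(Y_\e,W)-\lambda^{-2}\e^{-3}\mathcal Q(W)=f_\lambda+O(\e^{1/4}).
\]

\emph{Step 5: the derivative.} The function $g=F_\e-F_{\e/2}$ is $O(\e^{1/4})$, and $\partial_r^{18}g=O(\e^{-2})$ by \eqref{crude}. The Landau--Kolmogorov inequality on $[-1+\eta,1-\eta]$ yields
\[
\|\partial_rg\|_\infty\le C\big(\|g\|_\infty^{17/18}\|\partial_r^{18}g\|_\infty^{1/18}+\|g\|_\infty\big)\le C\e^{1/8}.
\]
Summing over the radii $2^{-j}\e$, we see that $\partial_rF_{2^{-j}\e}$ converges uniformly in $(r,\lambda)$ to a limit within $C\e^{1/8}$ of $\partial_rF_\e$. All the assertions follow.
\end{proof}

\begin{corollary}\label{cor:sign}
There are $r_+<1$, depending only on $\Lambda$, and absolute constants $\lambda_0,r_->0$ such that, for $0<\lambda\le\Lambda$,
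\begin{align}
|L_1(r)|&\le C\lambda^2\e^4r&&\text{if }0\le r\le1-\eta,\label{Lup}\\
L_1(r)&\le-C^{-1}\lambda^2\e^4&&\text{if }r_+\le r\le1-\eta,\label{Lwall}\\
L_1(r)&\ge C^{-1}\lambda^2\e^4r&&\text{if }0\le r\le\min(r_-,1-\eta)\text{ and }\lambda\le\lambda_0.\label{Laxis}
\end{align}
\end{corollary}
\begin{proof}
By Theorem~\ref{th:sign} and the continuity of $f_\lambda'(r)$, we can choose these constants so that $f_\lambda\le-1/3$ on $[r_+,1)$ for $\lambda\le\Lambda$, and $f_\lambda'\ge1/25$ on $[0,r_-]$ for $\lambda\le\lambda_0$. We then apply Proposition~\ref{prop:asym} and \eqref{defF}, recalling that $F_\e(0,\lambda)=0$ and that $M_{11}$ is comparable to $\e^{-1}$.
\end{proof}

\section{Convergence to a privileged orbit}\label{sec:conv}
\subsection{The Lyapunov functional}
Let $0<\lambda\le\Lambda$. We consider a weak solution on a time interval, starting at $0$, on which $|b|\le1-\eta$. We set
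\[
w\doteq u-u_X,\qquad\cE\doteq\tfrac12\|w\|^2+m,\qquad\cD\doteq\big(\|\nabla w\|^2+m\big)^{1/2},\qquad\gamma\doteq\tfrac12(1-\Lambda/\lambda_E).
\]
Then $\cE\le\cD^2$. Moreover $\dot X=ce_3+\av w$, so that
\begin{equation}\label{bdot}
\dot b=\av w_\perp,\qquad|\dot b|\le C\e^{-1/2}\cD.
\end{equation}

\begin{proposition}\label{prop:lyap}
For all $t_1\le t_2$,
\begin{equation}\label{lyap}
\big[\cE+\Phi(b)\big]_{t_1}^{t_2}+\gamma\int_{t_1}^{t_2}\cD^2\,dt\le0 .
\end{equation}
In addition, for $j=1,2$,
\begin{equation}\label{slow}
\Big|\frac d{dt}\big[b_j+(w,W^j)\big]-(ML)_j\Big|\le C\big(\cD+\e^{-1}\cD^2\big).
\end{equation}
\end{proposition}
\begin{proof}
Since $\partial_zv_X=-\partial_3v_X$, we have $\dot X\cdot\partial_Xv_X=-c\,\partial_3v_X+\av w\cdot\partial_Xv_X$. Expanding $v=v_X+w$ and using \eqref{held}, we get for $\varphi\in V_X$
\begin{multline}\label{key}
\cA(v;\varphi)+(\dot X\cdot\partial_Xv_X,\varphi)\\
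=-L\cdot\av\varphi+(\nabla w,\nabla\varphi)+\big(u\cdot\nabla w+w\cdot\nabla u_X+\av w\cdot\partial_Xv_X,\varphi\big).
\end{multline}
Take $\varphi=w$. The first term on the right is $\frac d{dt}\Phi(b)$, and $(u\cdot\nabla w,w)=0$. By Proposition~\ref{prop:held} and \eqref{mean}, the remaining terms containing $v_X$ are bounded by $C\e\|\nabla w\|^2$. Inequality \eqref{lyap} now follows from \eqref{lamE} and from Lemma~\ref{lem:lift} applied to the lifting $v_X$.

By \eqref{weak}, the left-hand side of \eqref{key} equals $(w,\partial_t\varphi)-\frac d{dt}(w,\varphi)$. Take $\varphi=W^j$. Then $L\cdot\av{W^j}=(ML)_j$ and $(\nabla w,\nabla W^j)=\dot b_j$, while
\[
(w,\partial_tW^j)=c(\partial_3w,W^j)+(w,\av w\cdot\partial_XW^j).
\]
This quantity and the last term of \eqref{key} are $O(\cD+\e^{-1}\cD^2)$, because $\|W^j\|\le C$ and $\|\nabla W^j\|+\|\partial_XW^j\|\le C\e^{-1/2}$.
\end{proof}

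Applying Young's inequality to $\frac d{dt}\Phi(b)=-L\cdot\dot b$ in \eqref{lyap}, we find
\begin{equation}\label{relax}
\big[\cE\big]_{t_1}^{t_2}+\frac\gamma2\int_{t_1}^{t_2}\cD^2\le C\e^{-1}\int_{t_1}^{t_2}|L|^2 .
\end{equation}
Let $\mu\doteq\lambda^2\e^{7/2}$, $w_0=w(0)$ and $\bar r(t)\doteq\max_{[0,t]}|b|$. By \eqref{Lup}, $\e^{-1}|L|^2\le C\mu^2|b|^2$. Gr\"onwall's lemma, and the Cauchy--Schwarz inequality on time intervals of length one, then give
\begin{equation}\label{fast}
\begin{gathered}
\cE(t)\le e^{-\gamma t/2}\|w_0\|^2+C\mu^2\bar r(t)^2,\qquad\int_0^t\cD^2\le C\big(\|w_0\|^2+\mu^2t\big),\\
\int_0^t\cD\le C\big(\|w_0\|+(1+t)\mu\,\bar r(t)\big).
\end{gathered}
\end{equation}

\subsection{Distance to the wall and to the axis}
After a short transient, $\cE$ is of order $\mu^2=\lambda^4\e^7$. This is much smaller than the variations of $\Phi$, which are of order $\lambda^2\e^4$. The ball is therefore trapped by the potential.

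\begin{proposition}\label{prop:conf}
Assume $r_+\le1-2\eta$. There is $\delta>0$ such that every weak solution with $|b_0|\le1-2\eta$ has the following properties on its whole interval of existence.
\begin{itemize}
\item[(i)] If $\|w_0\|\le\delta\sqrt\e$, then $|b|<1-5\eta/4$.
\item[(ii)] If $\lambda\le\lambda_0$, $b_0\ne0$ and $\|w_0\|\le\delta|b_0|\sqrt\e$, then $\inf|b|>0$.
\end{itemize}
\end{proposition}
\begin{proof}
We work on the maximal interval on which $|b|\le1-\eta$. By (i), it will turn out to be the whole interval. Let $T_0=\frac4\gamma|\log\mu|$, so that $e^{-\gamma T_0/2}=\mu^2$. By \eqref{bdot} and \eqref{fast},
\begin{equation}\label{transient}
|b(t)-b_0|\le C\e^{-1/2}\|w_0\|+C(1+T_0)\lambda^2\e^3\,\bar r(t)\qquad\forall t\le T_0 .
\end{equation}
The factor $(1+T_0)\lambda^2\e^3$ tends to $0$ with $\e$, uniformly in $\lambda\in(0,\Lambda]$.

(i) For small $\delta$ and $\e$, \eqref{transient} gives $|b|<1-3\eta/2$ on $[0,T_0]$. Suppose that $|b|$ first reaches this value at a time $t_1>T_0$. Then $\cE(t_1)\le C\mu^2$ by \eqref{fast}. For $t\ge t_1$, \eqref{lyap} and \eqref{Lwall} yield
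\[
\Phi(b(t))\le\Phi(1-3\eta/2)+C\lambda^4\e^7<\Phi(1-5\eta/4).
\]
Hence $|b|$ never reaches $1-5\eta/4$.

(ii) Now \eqref{transient} gives $|b_0|/2\le|b|\le2|b_0|$ on $[0,T_0]$. Let $t_1$ be the first time $t\ge T_0$ at which $|b|\le r_-$. If there is none, we are done. Otherwise set $a=|b(t_1)|$. Either $t_1=T_0$ and $\bar r(t_1)\le4a$, or $a=r_-$. In both cases \eqref{fast} gives $\cE(t_1)\le C\mu^2a^2$. By \eqref{lyap} and \eqref{Laxis},
\[
\Phi(b(t))\le\Phi(a)+C\lambda^4\e^7a^2<\Phi(a/2)\qquad\forall t\ge t_1,
\]
so $|b|>a/2$ from then on.
\end{proof}

\subsection{Proof of Theorem~\ref{th:second}}
(i) In this part the constants may depend on $\e$, $\lambda$ and the solution. Let $J=\sum_jL_j(b)(w,W^j)$. By \eqref{bdot}, \eqref{slow} and the positivity of $M$,
\[
\dot J\ge C^{-1}|L|^2-C\cD^2 .
\]
Set $g=(\cD^2+|L|^2)^{1/2}$ and $H=\cE+\Phi(b)-\delta_1J$. For $\delta_1>0$ small, \eqref{lyap} gives
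\begin{equation}\label{H}
\big[H\big]_{t_1}^{t_2}\le-C^{-1}\int_{t_1}^{t_2}g^2,\qquad|H-\Phi(b)|\le Cg^2 .
\end{equation}
Since $\cE$ is bounded by \eqref{lyap}, $H$ decreases to a finite limit $H_\infty$, and $g\in L^2(0,\infty)$. Then \eqref{relax} shows that $\cE(t)\to0$. Therefore $\Phi(b(t))\to H_\infty$.

The function $\Phi$ is analytic in $r\in[0,1-\eta]$. Hence there is $\alpha\in(0,1/2]$ such that $|\Phi-H_\infty|^{1-\alpha}\le C|L|$ wherever $\Phi$ is close enough to $H_\infty$. With \eqref{H}, this gives $(H-H_\infty)^{1-\alpha}\le Cg$ for large $t$. If $H$ reaches $H_\infty$, then $g=0$ almost everywhere afterwards. If not, the nonincreasing function $(H-H_\infty)^\alpha$ has derivative at most $-C^{-1}g$ for almost every large $t$. In both cases $g\in L^1(0,\infty)$.

By \eqref{bdot}, $b(t)$ has a limit $b_\infty$. Since $L(b(\cdot))$ is integrable, $L(b_\infty)=0$. Finally, \eqref{conv} follows from $\cE\to0$ and Proposition~\ref{prop:held}(i).

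\medskip
(ii) Take $\Lambda=\lambda$ and choose $\eta$ with $\max(|b_0|,r_+)\le1-2\eta$. We have $\|w_0\|=o(\sqrt\e)$. By Proposition~\ref{prop:conf}(i) and Theorem~\ref{th:exist}, global weak solutions exist, and all of them satisfy $|b|\le1-\eta$. Integrating \eqref{slow} and using \eqref{fast}, we obtain
\[
\Big|b(t)-b_0-\lambda^2\e^3\int_0^tF_\e(|b|,\lambda)\frac b{|b|}\Big|\le C\big(\|w_0\|+\e^{-1}\|w_0\|^2+(1+t)\mu\big).
\]
For $t=\tau/(\lambda^2\e^3)$ the right-hand side is $o(1)+O(\tau\e^{1/2})$. By Proposition~\ref{prop:asym}, $F_\e\to f_\lambda$ uniformly, and $f_\lambda(|b|)b/|b|$ is a Lipschitz vector field on $\{|b|\le1-\eta\}$. Gr\"onwall's lemma concludes the proof.\qed

\subsection{Proof of Theorem~\ref{th:main}}
We take $\lambda_0$ and $r_\pm$ from Corollary~\ref{cor:sign}, with $\Lambda=\lambda_0$.

A steady motion is a weak solution with $m=0$, because $w$ is then an admissible test function. Along it, $\cE$ and $b$ are constant, so \eqref{lyap} forces $u=u_X$. The steady motions with $|b|\le1-\eta$ thus correspond to the zeros of $L_1$. This function is analytic, positive on $(0,r_-]$ and negative on $[r_+,1-\eta]$. This proves (i).

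Under \eqref{data}, Proposition~\ref{prop:conf} keeps every weak solution away from the wall and from the axis. The solution of Theorem~\ref{th:exist} is then global. By Theorem~\ref{th:second}(i), whose proof has a threshold on $\e$ depending only on $\Lambda$ and $\eta$, every global solution converges to a steady motion, and $b_\infty\ne0$. Taking $u_0=u_{X_0}$ with $b_0$ arbitrarily small shows that the axial motion is unstable. This proves (ii).

The minimum of $\Phi$ on $[r_-,r_+]$ is attained at an interior point $r_j$. This point is an isolated critical point, hence a strict local minimum. By \eqref{lyap}, solutions that start close to the corresponding circle stay close to it. They converge by Theorem~\ref{th:second}(i), and the limit must lie on that circle. This proves (iii).\qed

\appendix
\section{The migration velocity near the wall}\label{app:wall}
\subsection{Reduction to a half-space}
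Let $X=(1-d)e_1$ with $d\to0$. On $\Pi_d=(\Pi-X)/d$ we set
\[
G_d(x)=d\,G(X+dx),\qquad S_d(x)=d^2S(X+dx),\qquad U_d(x)=\frac{U(X+dx)-U(X)}d .
\]
The integral $\n(S,G)$ is unchanged when it is written in terms of these fields. We have $|U_d|\le2\min(|x|,1/d)$, $|\nabla U_d|\le2$, and $U_d\to U_*=-2x_1e_3$ locally in $C^2$. The domains $\Pi_d$ increase to $\{x_1<1\}$.

We split $G_d$ and $S_d/(1-d)$ as in \eqref{split}, with a fixed cut-off supported in $B(0,1/2)$. The sources $h$ do not depend on $d$. The regular parts are therefore the orthogonal projections of their half-space analogues on an increasing family of subspaces with dense union. They converge strongly in the Dirichlet norm.

We claim that for $Z\in\{G_d,S_d\}$ and $8\le R\le1/d$,
\begin{equation}\label{decay}
\|\nabla Z\|_{L^2(|x|>R)}\le CR^{-3/2}.
\end{equation}
Let $\mathbb F\in L^2$ be supported in $\{|x|>R\}$, and let $\psi$ solve the Stokes problem $(\nabla\psi,\nabla\varphi)=(\mathbb F,\nabla\varphi)$ in $\Pi_d$. Then $\|\nabla\psi\|\le\|\mathbb F\|$, and $\psi$ solves the homogeneous system in $\Pi_d\cap B(0,R)$. The boundary is uniformly smooth at the scale $R\le1/d$. The local boundary estimate thus gives $|\nabla\psi|\le CR^{-3/2}\|\mathbb F\|$ in $\Pi_d\cap B(0,2)$. The same bound holds for $\psi$, which vanishes at $e_1$. Since $(\mathbb F,\nabla Z)=(\nabla\psi,\nabla Z^r)=-(h_{Z^\infty},\psi)$, we obtain \eqref{decay}.

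Extend $Z$ by zero. It vanishes on a fixed portion of the shell $\{R<|x|<2R\}$, so the Poincar\'e inequality gives
\begin{equation}\label{decay2}
\|Z\|_{L^2}+R\|\nabla Z\|_{L^2}\le CR^{-1/2}\qquad\text{on this shell}.
\end{equation}
The same bound holds with $R=1/d$ on $\{|x|>1/d\}$, by integrating along $x_2$ up to the wall. We sum over dyadic shells. The region $\{|x|>R\}$ contributes $O(1/R)$ to $\n(S,G)$, uniformly in $d$. Hence
\[
\lim_{r\to1}f_0(r)=f_*\doteq-\,\mathrm{p.v.}\int_{x_1<1}G_*\cdot F_*,\qquad F_*\doteq U_*\cdot\nabla S_*+S_*\cdot\nabla U_*,
\]
where $G_*,S_*$ are the half-space fields. In the original variables, \eqref{decay2} also gives $\|G\|\le Cd^{1/2}$ and $\|\rho_1|S|+\rho_1^2|\nabla S|\|\le C$. By \eqref{nbound} and \eqref{defY}, $\|\nabla Y\|\le C$ and $|f_\lambda-f_0|\le Cd^{1/2}$, with $C$ depending only on $\Lambda$. It remains to compute $f_*$.

\subsection{Computation of the limit}
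Set $y=1-x_1$, so that $U_*=2(y-1)e_3$. The subscripts $y$ and $\parallel$ denote the components along $-e_1$ and along the wall. We take the Fourier transform in $(x_2,x_3)$, with variable $k=(k_2,k_3)$ and $a=|k|$. A Stokes flow with force $F$ satisfies
\[
(\partial_y^2-a^2)^2\hat u_y=\mathcal R\hat F\doteq a^2\hat F_y+\partial_y(ik\cdot\hat F_\parallel),\qquad\hat u_y=\partial_y\hat u_y=0\ \text{ at }y=0 .
\]
The Green function of this problem is $g_a(y,h)=a^{-3}g(ay,ah)$, where
\[
g(y,h)=\tfrac14\big[(1+|y-h|)e^{-|y-h|}-(1+y+h+2yh)e^{-y-h}\big].
\]
Evaluating at $h=1$, we have
\[
\hat G_{*y}=-a^2g_a,\qquad\hat G_{*\parallel}=-ik\,\partial_yg_a,\qquad\hat S_{*y}=\tfrac{20\pi}3\,ik_3(a^2+\partial_h^2)g_a .
\]
Using $\dv S_*=0$ and an integration by parts,
\[
\mathcal R\hat F_*=-2ik_3(y-1)(\partial_y^2-a^2)\hat S_{*y},\qquad\int_0^\infty\overline{\hat G_*}\cdot\hat F_*\,dy=-\int_0^\infty g_a\,\mathcal R\hat F_*\,dy .
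\]
The non-integrable part of $G_*\cdot F_*$ is odd. We may therefore compute the principal value by removing thin slabs around $y=1$, and apply Plancherel's formula on each plane. The product of the two whole-space terms cancels on $|y-1|<1$, and what remains is absolutely integrable in $(y,k)$. Integrating first in $y$ and then over the direction of $k$, we get $f_*=\frac{10}3\int_0^\infty j(h)\,dh/h$, where
\[
j(h)=\int_0^\infty g(y,h)(y-h)\big[(2h-1)e^{-y-h}-e^{-|y-h|}\big]dy=-\tfrac14h^2\big(1-\tfrac23h+h^2\big)e^{-2h}.
\]
Thus $f_*=-\frac{10}3\cdot\frac14\big(\frac14-\frac16+\frac38\big)=-\frac{55}{144}$. This is the second assertion of Theorem~\ref{th:sign}.

\section{The migration velocity near the axis}\label{app:axis}
\subsection{Reduction to a single integral}
We have $S=-\frac{20\pi}3r\,\Sigma$, where $\Sigma$ is the Stokes flow with force $e_1\partial_3\delta_X+e_3\partial_1\delta_X$. By \eqref{split}, $\n(\Sigma,G)$ is continuous in $r$. Placing the poles at the origin, we get
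\begin{equation}\label{slope}
f_0'(0)=\frac{20\pi}3\int_\Pi G\cdot\big(-|x_\perp|^2\partial_3\Sigma-2(x_\perp\cdot\Sigma_\perp)e_3\big).
\end{equation}
Both factors belong to $L^2(\Pi)$. We take the Fourier transform $\hat\varphi=\int\varphi\,e^{-ikx_3}dx_3$ with $k>0$, and use the polar coordinates $(s,\theta)$ of $kx_\perp$. In these variables the wave number is $1$ and the cross-section is the disk $\{s<k\}$. All the fields below have the form
\[
u=\frac{\xi(s)}s\cos\theta\,e_s-T(s)\sin\theta\,e_\theta+iA(s)\cos\theta\,e_3,\qquad p=P(s)\cos\theta .
\]
Let $\vartheta=s\frac d{ds}$ and $\cL=s^{-2}(\vartheta^2-1)-1$. The kernel of $\cL$ is spanned by the modified Bessel functions $I_1,K_1$. The field $u$ is solenoidal if and only if $sT=\vartheta\xi-s^2A$. In that case the Stokes system with a force $F$ of the same form is equivalent to
\begin{equation}\label{chain}
(\cL P)\cos\theta=\dv F,\qquad\cL A=P-A_F,\qquad\cL\xi=\vartheta P+2A-\xi_F .
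\end{equation}
These are its divergence, its axial component and its radial component. For $\alpha,\beta,\gamma\in\ker\cL$, we denote by $[\alpha,\beta,\gamma]$ the homogeneous solution
\[
P=2\alpha,\qquad A=(\vartheta+2)\alpha+\beta,\qquad\xi=s^2\alpha+\vartheta\beta+\gamma,\qquad sT=\beta+\vartheta\gamma .
\]
The transforms of $|x|^{-1}$ and $|x|^{-3}$ are $2K_0(s)$ and $2k^2K_1(s)/s$, and $\Sigma^\infty=\frac1{4\pi}x\,x_1\partial_3|x|^{-3}$. Therefore
\[
4\pi\hat G^\infty=[K_1,-K_1,-K_1],\qquad2\pi\hat\Sigma^\infty=ik\,[K_1,0,0].
\]
Define $g=4\pi\hat G$ and $\sigma=2\pi\hat\Sigma/(ik)$. By uniqueness for the Stokes problem in the cross-section, they are obtained by adding multiples of $I_1$ to the entries of these triples, so that $\xi=T=A=0$ at $s=k$. Plancherel's formula turns \eqref{slope} into
\begin{equation}\label{slope2}
f_0'(0)=\frac5{6\pi}\int_0^\infty\frac{Q(k)}{k^2}dk,\qquad Q(k)\doteq\frac1\pi\int_{s<k}\bar g\cdot F,\qquad F\doteq s^2\sigma-2i\xi_\sigma\cos\theta\,e_3 .
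\end{equation}

\subsection{A closed formula for $Q$}
Set
\[
\kappa=k^2,\qquad t=\frac{kI_2(k)}{I_1(k)},\qquad n=t(t+3),\qquad\Theta=n(t+2)-\kappa(t+1).
\]
We shall see in Lemma~\ref{lem:poly} that $\Theta>0$. Write $Z^\flat=(\vartheta-1)Z$. If $Z=jK_1+cI_1$, the Wronskian identity gives $Z^\flat(k)=tZ(k)-j/I_1(k)$. One checks from this that the boundary conditions are solved by the following values at $s=k$. Here and below, \emph{all listed boundary values are multiplied by $I_1(k)\Theta$}.
\[
\begin{array}{c|ccc}
&\alpha&\beta&\gamma\\\hline
\sigma&t(t+2)&-\kappa(t+1)&\kappa\\
g&n&-n-\kappa(t+1)&2\kappa-n
\end{array}
\]
For $\sigma$ it follows that $\alpha^\flat=\kappa(t+1)-3t(t+2)$ and $\gamma^\flat=\kappa t$. For $g$ it follows that
\begin{equation}\label{traction}
P_g=2n,\qquad\vartheta A_g=2\kappa t,\qquad T_g'=2(\kappa-n).
\end{equation}

We next solve \eqref{chain} with the force $F$ of \eqref{slope2}. For this force, $\dv F=4\xi_\sigma\cos\theta$, $A_F=s^2A_\sigma-2\xi_\sigma$ and $\xi_F=s^2\xi_\sigma$. If $\sigma=[\alpha,\beta,\gamma]$, a particular solution $u_*$ is
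\begin{align*}
P_*&=\tfrac23s^2\alpha^\flat+(s^2-2\vartheta)\beta+2\vartheta\gamma,\\
A_*&=-\tfrac1{24}s^4\alpha+\beta+\tfrac12s^2\gamma,\\
\xi_*&=\tfrac18s^4\alpha-\big(\tfrac1{24}s^4+\tfrac12s^2\big)\alpha^\flat+\big(\tfrac13s^2+1\big)\gamma^\flat,\\
sT_*&=\tfrac18s^4\alpha-\tfrac12s^2\alpha^\flat-s^2\beta+\big(s^2-\tfrac16s^4\big)\gamma+\big(\tfrac13s^2-1\big)\gamma^\flat .
\end{align*}
This is verified with the following identities, valid for $Z\in\ker\cL$:
\begin{gather*}
\vartheta Z^\flat=s^2Z-Z^\flat,\qquad\cL(s^{2j}Z)=4js^{2j-2}\big((j+1)Z+Z^\flat\big),\\
\cL(s^{2j}Z^\flat)=4j(j-1)s^{2j-2}Z^\flat+(4j+2)s^{2j}Z .
\end{gather*}
Near $s=0$ we have $\alpha^\flat=-2/s+O(s)$, while $\beta$ and $\gamma$ are multiples of $I_1$. Hence $u_*$ is Lipschitz, $P_*$ is bounded and $u_*(0)=e_1$. Since $g$ is generated by the force $4\pi e_1\delta_0$, Green's formula gives
\begin{equation}\label{green}
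Q=4+\big[T_g'\,sT_*+(\vartheta A_g)A_*-P_g\,\xi_*\big]_{s=k}.
\end{equation}
By the table, the boundary values of $u_*$ are
\begin{align*}
24A_*&=\kappa^2(12-2t-t^2)-24\kappa(t+1),\\
24\xi_*/\kappa&=-\kappa^2(t+1)+\kappa(6t^2+8t-12)+36t^2+96t,\\
24sT_*/\kappa&=-4\kappa^2+\kappa(3t^2+26t+36)+36t^2+48t .
\end{align*}
Inserting these and \eqref{traction} in \eqref{green}, and restoring the factors $I_1(k)\Theta$, we obtain
\begin{equation}\label{closed}
Q=4\Big(1-\frac{N}{12\Theta^2}\,\frac{\kappa}{4I_1(k)^2}\Big),
\end{equation}
where
\[
N=4\kappa^3-(9t^2+53t+36)\kappa^2+t(9t^3+61t^2+114t+48)\kappa+72t^2(t+2)(t+3).
\]
An expansion shows that $Q\sim-k^4/36$ as $k\to0$, whereas $Q\to4$ as $k\to\infty$. The integrand in \eqref{slope2} thus changes sign, and a quantitative bound is needed.

\subsection{Lower bound on the integral}
\begin{lemma}\label{lem:poly}
For all $k>0$ we have $\Theta>0$ and $N\le(12+5\kappa)\Theta^2$.
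\end{lemma}
\begin{proof}
Define $\nu$ by $\kappa=t(t+4-\nu)$, so that $\Theta=t\big(2+(t+1)\nu\big)$. Bessel's equation gives $k\,dt/dk=\kappa-t^2-2t$. Consequently
\[
k\frac{dt}{dk}=t(2-\nu),\qquad k\frac{d\nu}{dk}=2t(1-\nu)-\nu(4-\nu).
\]
We claim that
\begin{equation}\label{nu}
\nu<1,\qquad3\nu<t<(t+3)\nu .
\end{equation}
These inequalities hold for small $k$, where $\nu=t/3-t^2/18+O(t^3)$. Suppose that one of the functions $1-\nu$, $t-3\nu$, $(t+3)\nu-t$ is the first to vanish. At that point its derivative $k\,d/dk$ equals $3$, $12\nu^2$ or $t\nu(4-\nu)$, respectively. Each of these is positive, which is impossible at a first zero. This proves \eqref{nu}, and hence $\Theta>0$.

Expanding $R\doteq\big((12+5\kappa)\Theta^2-N\big)/t^2$ in powers of $\nu$, we find
\begin{multline*}
R=96t+2t^2-20t^3-4t^4+\big(23t^2(t+3)+10t^2-82t-192\big)\nu\\
+(5t^4+30t^3+34t^2+29t+48)\nu^2-(5t^3+10t^2+t)\nu^3 .
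\end{multline*}
Since $\nu<1$, the second line is at least
\[
\big(5(t+3)^2(t^2-t+1)+4t^2+43t+3\big)\nu^2\ge5t^2(t^2-t+1)+43t\nu^2 .
\]
In the first line we use $(t+3)\nu>t$ and $192\nu<64t$. Using $t>3\nu$ once more, we conclude that
\[
\frac Rt\ge32+6t+t(t-1)^2+10t\nu-82\nu+43\nu^2\ge32(1-\nu)^2+41\nu^2>0.\qedhere
\]
\end{proof}

The power series of $I_1$ gives $2I_1(k)/k\ge1+\kappa/8+\kappa^2/192\ge(1+\kappa/16)^2$. By \eqref{closed} and Lemma~\ref{lem:poly},
\[
Q(k)\ge4\Big(1-\frac{1+5k^2/12}{(1+k^2/16)^4}\Big).
\]
We substitute $k=4x$ in \eqref{slope2} and obtain
\[
f_0'(0)\ge\frac5{6\pi}\int_0^\infty\Big(\sum_{j=1}^4\frac1{(1+x^2)^j}-\frac{20}{3(1+x^2)^4}\Big)dx
=\frac5{6\pi}\Big(\frac{35\pi}{32}-\frac{20}3\cdot\frac{5\pi}{32}\Big)=\frac{25}{576}.
\]
This completes the proof of Theorem~\ref{th:sign}.\qed

\end{document}
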